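\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\renewcommand{\O}{\mathcal{O}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mB}{\mathcal{B}}
\newcommand{\mK}{\mathcal{K}}
\newcommand{\mR}{\mathcal{R}}
\newcommand{\mT}{\mathcal{T}}
\newcommand{\mX}{\mathcal{X}}
\newcommand{\mZ}{\mathcal{Z}}
\newcommand{\Db}{D^b}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\RHom}{\mathrm{RHom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\RGamma}{\mathrm{R}\Gamma}
\newcommand{\Cone}{\mathrm{Cone}}
\newcommand{\GL}{\mathrm{GL}}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
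\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Indecomposability of Kuznetsov components up to phantoms]{Indecomposability up to phantoms for Kuznetsov components of hypersurfaces of prime power degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X \subset \P^{n+1}$ be a smooth complex Fano hypersurface of dimension $n \geq 3$ and degree $d \geq 3$. We show that if $d$ is a prime power, then in any semiorthogonal decomposition of the Kuznetsov component of $X$ into two pieces, one piece is zero or a universal phantom. In particular, the Kuznetsov component contains no exceptional objects. If moreover $2d > n+2$, the maximal length of an exceptional collection on $X$ equals the Fano index. The main step, valid for all $d \geq 3$, is that decompositions of the Kuznetsov component have no monodromy.
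\end{abstract}

\maketitle

\section{Introduction}

Once a semiorthogonal decomposition of a derived category is found, one would like to know whether its components can be split further. The standard obstructions come from the canonical class. By an argument of T.~Bridgeland \cite{bridgeland} a connected Calabi--Yau category is indecomposable, and K.~Kawatani and S.~Okawa \cite{kawatani-okawa} proved the same for varieties with enough canonical forms. This paper deals with components of Fano varieties, where these obstructions are usually not available.

Let $X \subset \P^{n+1}$ be a smooth complex Fano hypersurface of degree $d$, and let $i = n+2-d$ be its index. The \emph{Kuznetsov component} $\mA_X$ is defined by the decomposition
\[
  \Db(X) = \langle \mA_X, \O_X, \O_X(1), \ldots, \O_X(i-1) \rangle .
\]
For quadrics and for cubic surfaces it is generated by exceptional objects, so we assume that $d \geq 3$ and $n \geq 3$. The following is a consequence of the work of A.~Kuznetsov.

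\begin{theorem}[{\cite{kuznetsov-cy}}]\label{thm:cy}
If $d$ divides $n+2$, then $\mA_X$ is a connected Calabi--Yau category, and hence is indecomposable.
\end{theorem}

In the other cases $\mA_X$ is only a fractional Calabi--Yau category. This does not prevent decompositions, as the cubic surface shows \cite[Ex.~5.9]{kuznetsov-cy}. L.~Pertusi and P.~Stellari \cite{pertusi-stellari} raised the question of indecomposability already for cubic threefolds. A weaker question is whether $\mA_X$ contains an exceptional object, that is, whether the collection of line bundles above can be extended. For Fano threefolds this question and the maximal length of an exceptional collection are discussed by V.~Przyjalkowski \cite{przyjalkowski}. Sometimes the Euler form answers it, but not in general. For example, for a cubic of dimension $11$ the Euler form on the topological $K_0$ of $\mA_X$ is that of the quiver $A_2$.

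We settle the question of indecomposability up to phantoms, in all dimensions, when $d$ is a prime power. This includes all cubics, quartics and quintics. Recall from \cite{gorchinskiy-orlov} that a nonzero admissible subcategory $\mB \subset \Db(X)$ is a \emph{universal phantom} if the Grothendieck group and the Hochschild homology of $\mB \boxtimes \Db(Y)$ vanish for every smooth projective variety~$Y$.

\begin{theorem}[{= Theorem~\ref{thm:main}}]\label{thm:main intro}
Let $X$ be a smooth Fano hypersurface of dimension $n \geq 3$ and degree $d \geq 3$, and let $q$ be the largest prime power dividing $d$. In any semiorthogonal decomposition $\mA_X = \langle \mB_1, \mB_2 \rangle$ one of the components has a free Grothendieck group of rank at most $d-q$. If $d$ is a prime power, this component is zero or a universal phantom, and $\mA_X$ contains no exceptional objects.
\end{theorem}

When the index is smaller than the degree, the method applies to all exceptional objects on $X$.

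\begin{theorem}[{= Theorem~\ref{thm:length}}]\label{thm:length intro}
In the same setting assume that $2d > n+2$. Then any exceptional collection in $\Db(X)$ has length at most $n+2-q$. If $d$ is a prime power, the maximal length equals the index of $X$.
\end{theorem}

\begin{remark}
We do not prove that $\mA_X$ contains no phantoms, and we do not know whether it can contain an exceptional object when $d$ is not a prime power. A phantom has no Bridgeland stability conditions, so for prime power degrees Theorem~\ref{thm:main intro} does exclude all nontrivial decompositions whose components admit one.
\end{remark}

Both theorems reduce to linear algebra as soon as the decomposition is defined on the generic hypersurface, over the field of rational functions in the coefficients of the equation. By a theorem of P.~Belmans, S.~Okawa and A.~Ricolfi \cite{bor} it is always defined over a finite extension of this field. The extension is nontrivial for even-dimensional quadrics and for cubic surfaces, and our main task is to show that it is trivial in our case (Theorem~\ref{thm:monodromy}).

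Let $f$ be the equation of $X$, and let $a$ be the remainder of $n+2$ modulo $d$. The linkage class shows that on $\mA_X$ a form $p$ of degree $a$ behaves as an anticanonical section. As a result, an admissible subcategory of $\mA_X$ defines a twist functor on the divisor $Z = \{f = p = 0\}$, and the kernel of this functor is rigid. The divisor does not change when we add a multiple of $p$ to $f$, so neither does the kernel. Since the multiples of various $p$ span the space of all equations, this leaves no room for ramification. Finally, we recover the subcategory from the twist functors on a pencil of divisors.

Twist functors attached to admissible subcategories appear in \cite{addington, halpern-leistner-shipman}, and for residual categories in \cite{kuznetsov-perry}. D.~Pirozhkov \cite{pirozhkov-dp} used them on anticanonical curves to classify the admissible subcategories of $\Db(\P^2)$. Deformations of a hypersurface that preserve a divisor on it were used by C.~Voisin \cite{voisin} for the generic Torelli problem.

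\textbf{Structure of the paper}. In Section~\ref{sec:divisors} we prove that families of rigid objects on divisors of the generic hypersurface are Galois invariant. In Section~\ref{sec:twists} we construct such a family from an admissible subcategory. We combine the two in Section~\ref{sec:monodromy}, and deduce Theorems~\ref{thm:main intro} and~\ref{thm:length intro} in Section~\ref{sec:grothendieck}.

\textbf{Notation}. We fix $n \geq 3$ and $3 \leq d \leq n+1$, and write
\[
  i = n+2-d = a+m, \qquad 0 \leq a < d, \qquad d \mid m .
\]
In view of Theorem~\ref{thm:cy}, \emph{we assume that $a > 0$ in Sections~\ref{sec:divisors}--\ref{sec:monodromy}}. Let $V$ be a complex vector space of dimension $n+2$, let $\P = \P(V)$, and let $S_k = S^k V^\vee$. We write $U$ for $S_d$ considered as an affine space, $K = \C(U)$ for its function field, and $\mX \to U$ for the universal hypersurface. An open subset is \emph{big} if its complement has codimension at least two.

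All functors are derived and dg-enhanced. Fourier--Mukai kernels act from the first factor to the second, and we denote a functor and its kernel by the same letter. For an admissible subcategory $\mB \subset \Db(X)$ and $E \in \Db(X)$ we write
\[
  P E \to E \to P^\perp E, \qquad PE \in \mB, \quad \RHom(\mB, P^\perp E) = 0,
\]
for the projection triangle. The projector $P$ has a kernel, compatible with base change \cite{kuznetsov-bc}.

\section{Divisors on the generic hypersurface}
\label{sec:divisors}

Let $Q = \P(S_a)$ be the space of nonzero forms of degree $a$ up to a scalar. Let $M$ be the total space of the vector bundle on $Q$ whose fiber at $p$ is $S_d / pS_{d-a}$. The projection
\[
  \pi\colon U \times Q \to M
\]
is a Zariski locally trivial fibration whose fibers are the affine spaces $f + pS_{d-a}$. Let $M^\circ \subset M$ be the open subset where $f$ and $p$ are coprime. Over it we have a flat projective family $\mZ \to M^\circ$ of complete intersections $Z = \{f = p = 0\}$. They have dimension $n-1 \geq 2$ and dualizing sheaf $\omega_Z = \O_Z(-m)$.

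\begin{lemma}\label{lem:vector fields}
The locus $M^+ \subset M^\circ$ where $\Hom(\Omega^1_Z, \O_Z) = 0$ is a big open subset of $M^\circ$.
\end{lemma}

\begin{proof}
The space of vector fields on $Z$ is the kernel of the map $H^0(T_\P|_Z) \to H^0(N_{Z/\P})$. Both spaces have constant dimension, so $M^+$ is open. A smooth complete intersection of dimension at least two which is neither a linear space nor a quadric has no vector fields \cite[Th.~3.1]{benoist}. The singular $Z$ are parametrized by an irreducible proper closed subset of $M^\circ$, because the variety of triples $(f,p,x)$ with $f(x) = p(x) = 0$ and $(df \wedge dp)(x) = 0$ is irreducible. So it is enough to find one singular $Z$ without vector fields. Note that by the Euler sequence any vector field on $Z$ comes from an endomorphism of its linear span.

If $(d,a) \neq (3,1)$, take $f = gl$, where $p$, $g \in S_{d-1}$ and $l \in S_1$ are general. A vector field on $Z$ preserves the irreducible component $\{g = p = 0\}$, which is smooth and is not a quadric. Hence it vanishes on this component. Then the component lies in an eigenspace of the endomorphism, and since it has the same span as $Z$, the endomorphism is scalar.

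If $(d,a) = (3,1)$, choose nonzero numbers $u_1, \ldots, u_{n+2}$ with zero sum, and take $p = \sum x_k$ and $f = \sum u_k^{-2} x_k^3$. Then $Z$ is singular at the point $u$. After subtracting a multiple of the Euler field, a vector field $\sum l_k \partial_k$ on $Z$ gives a relation $\sum u_k^{-2} l_k x_k^2 = pg$ with $g \in S_2$. The coefficients $g_{jk}$ of the monomials $x_jx_k$ in $g$ satisfy $g_{jk} + g_{kl} + g_{jl} = 0$ for all distinct $j,k,l$. As there are at least five variables, they all vanish. So $g$ is a combination of the squares $x_k^2$. These have no linear syzygies, so every $l_k$ is a multiple of $p$, and the vector field is zero on $Z$.
\end{proof}

\begin{definition}
A finite Galois extension $L/K$ is \emph{symmetric} if the branch divisor in $U$ of the normalization of $U$ in $L$ is $\GL(V)$-invariant.
\end{definition}

The next lemma says that such an extension has nothing in common with the extensions that come from $M$, even along a divisor in $M$.

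\begin{lemma}\label{lem:disjoint}
Let $L/K$ be symmetric. Let $D \subset M$ be an irreducible closed subset of codimension at most one, let $D'$ be its normalization in a finite extension of $\C(D)$, and put $W = D' \times_M (U \times Q)$. If $W$ dominates $U$, then $\C(W) \otimes_K L$ is a field.
\end{lemma}

\begin{proof}
The variety $W$ is normal and irreducible, and it is finite over $U \times Q$. Suppose the claim fails. Since $L/K$ is Galois, some intermediate field $K \subsetneq K' \subset L$ then embeds into $\C(W)$ over $K$. Let $U'$ be the normalization of $U$ in $K'$. We get a proper surjective map $W \to U'$ over $U$.

Since $U$ is simply connected, by purity of the branch locus there is a prime divisor $B' \subset U'$ with ramification index $e \geq 2$. Its image $B \subset U$ is a component of the branch divisor of $L$, hence is $\GL(V)$-invariant. Let $\tau$ be the reduced equation of $B$. Choose a general point $f_0' \in B'$ with image $f_0 \in B$, and let $\varphi \in S_d^\vee$ be the differential of $\tau$ at $f_0$. It is nonzero. Let $\Sigma \subset Q$ be the image of the fiber of $W$ over $f_0'$. It is nonempty and closed, and its codimension is at most that of $D$.

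Near $f_0'$ the function $\tau$ is a unit times the $e$-th power of an equation of $B'$. Take a point of $W$ over $(f_0', p)$, and restrict $\tau$ to the fiber of $W \to D'$ through this point. That fiber is the affine space $f_0 + pS_{d-a}$, and we see that the restriction vanishes to order at least two at $f_0$. Thus
\[
  \Sigma \subset \P(H), \qquad \text{where } H = \{\, p \in S_a \mid \varphi(pS_{d-a}) = 0 \,\}.
\]
Since $S_a S_{d-a} = S_d$, the subspace $H$ is proper. It follows that $D$ is a divisor, $H$ is a hyperplane, and $\Sigma = \P(H)$.

Consider the graded Artinian Gorenstein quotient of $S^\bullet V^\vee$ with socle functional $\varphi$. Its component of degree $a$ is $S_a/H$, which is one-dimensional. By Macaulay's bound the component of degree $d-1$ is one-dimensional, and by duality so is the component of degree one. Hence $\varphi$ is the evaluation at a nonzero vector $x_0 \in V$, and $\Sigma = \{p \mid p(x_0) = 0\}$. The invariance of $B$ gives $\varphi(l \cdot \partial_v f_0) = 0$ for all $l \in S_1$ and $v \in V$, so $f_0$ is singular at $x_0$. Therefore $B$ is the discriminant. Since $f_0$ is general in $B$, the point $x_0$ is a double point and the only singularity of the hypersurface $X_{f_0}$.

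Varying $f_0'$ and passing to the closure, we find that $\pi^{-1}(D)$ contains all pairs $(f,p)$ such that $p$ vanishes at a singular point of $X_f$. Now say that $p$ is \emph{tangent} to $X_f$ at a smooth point $x$ if $p(x) = 0$ and $dp(x)$ is a nonzero multiple of $df(x)$. In this case $f - pg$ is singular at $x$ for a suitable $g \in S_{d-a}$, so again $(f,p) \in \pi^{-1}(D)$. For smooth $X_f$ the closure of the set of tangent forms is an irreducible hypersurface $X_f^\vee \subset Q$, the dual variety of the $a$-th Veronese embedding of $X_f$. Since $\pi^{-1}(D)$ is an irreducible divisor, its fiber over a general $f$ is exactly $X_f^\vee$. For dimension reasons the fiber of $W$ over a general point of $U'$ then surjects onto $X_f^\vee$.

The triples $(f',x,p)$, where $f' \in U'$ lies over $f$ and $p$ is tangent to $X_f$ at a smooth point $x$, form an irreducible variety: it is smooth over $U'$ with irreducible generic fiber. The image of $W$ in $U' \times Q$ is closed, so it contains $(f',p)$ for every such triple. In particular, $\Sigma$ contains the form $l \cdot l_1^{a-1}$, where $l$ is the tangent hyperplane at any smooth point of $X_{f_0}$ and $l_1 \in S_1$ is general. So all these tangent hyperplanes pass through $x_0$. This means that the derivative of $f_0$ along $x_0$ vanishes on $X_{f_0}$, and hence vanishes identically. But then $x_0$ is a point of multiplicity $d \geq 3$ on $X_{f_0}$, a contradiction.
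\end{proof}

\begin{definition}
A bounded complex of coherent sheaves $G$ on a projective scheme over a field $\Bbbk$ is \emph{rigid} if $\Hom(G,G) = \Bbbk$ and $\Ext^t(G,G) = 0$ for $t < 0$ and for $t = 1$.
\end{definition}

The map $\pi$ restricts to a flat morphism $Q_K \to M^\circ$. For any scheme $\Omega$ over $M^\circ$ we write $\mZ^2_\Omega$ for the base change of $\mZ \times_{M^\circ} \mZ$.

\begin{proposition}\label{prop:descent}
Let $L/K$ be a symmetric extension with Galois group $\Gamma$, and let $\Omega \subset Q_L$ be a $\Gamma$-invariant big open subset. Let $\mT$ be an $\Omega$-perfect complex on $\mZ^2_\Omega$ whose derived restriction to every fiber is rigid. Then there is a big open subset of $\Omega$ over which $\sigma^* \mT \cong \mT$ for all $\sigma \in \Gamma$.
\end{proposition}

\begin{proof}
By \cite[Th.~4.2.1, Cor.~4.3.3]{lieblich}, the stack of relatively perfect complexes on the fibers of $\mZ^2_{M^\circ} \to M^\circ$ which are simple and have no negative self-extensions is a $\mathbb{G}_m$-gerbe over an algebraic space locally of finite presentation over $M^\circ$. Its relative tangent spaces are the groups $\Ext^1$. Let $N$ be the open subspace where it is unramified over $M^\circ$. The complex $\mT$ defines a morphism $s\colon \Omega \to N$ over $M^\circ$. The diagonal of $N$ over $M^\circ$ is an open embedding, so the equalizer $\Omega'$ of all the maps $s \circ \sigma$ is a $\Gamma$-invariant open subscheme of $\Omega$. We claim that it is big.

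Let $\xi \in \Omega$ be a point of codimension at most one. By flatness its image $b \in M$ has codimension at most one. Let $\Omega_b$ be the fiber of $\Omega$ over $b$, and let $\kappa'$ be a finite extension of the residue field $\kappa(b)$. Apply Lemma~\ref{lem:disjoint} to the closure $D$ of $b$ and to $\kappa'$. The scheme $\Omega_b \otimes_{\kappa(b)} \kappa'$ is open in a finite \'etale cover of a localization of $W$, and the generic fiber of this cover is the spectrum of the field $\C(W) \otimes_K L$. So $\Omega_b$ is geometrically integral over $\kappa(b)$. On the other hand, the fiber $N_b$ is a disjoint union of spectra of finite extensions of $\kappa(b)$. Therefore $s|_{\Omega_b}$ factors through a $\kappa(b)$-point of $N_b$, and it is $\Gamma$-invariant. Thus $\xi \in \Omega'$.

Over $\Omega'$ we get $\sigma^*\mT \cong \mT \otimes \mathcal{L}_\sigma$ for a unique $\mathcal{L}_\sigma \in \mathrm{Pic}(\Omega') = \Z$. The group $\Gamma$ acts trivially on $\mathrm{Pic}(\Omega')$, so $\sigma \mapsto \mathcal{L}_\sigma$ is a homomorphism from a finite group to $\Z$. Hence it is trivial.
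\end{proof}

\section{Twist functors}
\label{sec:twists}

In this section $X$ is a smooth hypersurface of dimension $n$ and degree $d$ over a field $\Bbbk \supset \C$, and $\mB \subset \mA_X$ is an admissible subcategory.

For any hypersurface $\iota\colon Y \hookrightarrow \P^N$ of degree $d$ there is a functorial triangle
\[
  \iota^*\iota_* E \to E \xrightarrow{\ \epsilon\ } E(-d)[2],
\]
where $\epsilon$ is the \emph{linkage class} \cite{kuznetsov-markushevich}. The following lemma is a form of Kuznetsov's periodicity theorem \cite[Lem.~4.2]{kuznetsov-v14}. Its relation to the linkage class is explained in \cite{pirozhkov-torelli}.

\begin{lemma}\label{lem:periodicity}
Assume that $d \leq N$, and that $E \in \Perf(Y)$ satisfies $\RGamma(E(-k)) = 0$ for $0 \leq k \leq N-d$. Then for every $c \geq 0$ the cone of $\epsilon^c\colon E \to E(-cd)[2c]$ lies in the triangulated subcategory generated by $\O_Y(-cd), \ldots, \O_Y(-1)$.
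\end{lemma}

\begin{proof}
By Beilinson's theorem $\iota_* E$ lies in $\langle \O(-d), \ldots, \O(-1) \rangle \subset \Db(\P^N)$. This settles the case $c = 1$, and $\epsilon^c$ is a composition of twists and shifts of $\epsilon$.
\end{proof}

\begin{lemma}\label{lem:duality}
Let $G \in \Db(X)$ satisfy $\RHom(\mB, G) = 0$ and $\RGamma(G(-k)) = 0$ for $0 \leq k < m$. Then $\RHom(G, E(-a)) = 0$ for all $E \in \mB$.
\end{lemma}

\begin{proof}
Since $\omega_X = \O_X(-a-m)$, by Serre duality the functor $\RHom(G,-)$ vanishes on $E(-a-m)$ and on $\O_X(-a-m), \ldots, \O_X(-a-1)$. Now apply Lemma~\ref{lem:periodicity} with $c = m/d$.
\end{proof}

Let $j\colon Z \hookrightarrow X$ be any divisor in $|\O_X(a)|$. The line bundles $\O_Z, \ldots, \O_Z(m-1)$ form an exceptional collection, which is empty if $m = 0$. Let $\mK \subset \Perf(Z)$ be its right orthogonal, and let
\[
  \Pi' \to \O_\Delta \to \Pi
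\]
be the triangle of kernels on $Z \times Z$ in which $\Pi$ is the left projector to $\mK$. Explicitly, $\Pi$ is the convolution of the kernels $\Cone(\O_Z(-k) \boxtimes \O_Z(k) \to \O_\Delta)$, applied in the order $k = m-1, \ldots, 0$.

\begin{definition}\label{def:twist}
The \emph{twist functor} of $\mB$ on $Z$ is $T = \Cone(j^* P j_* \to \mathrm{id})$. We denote by $\mT$ the kernel of the composition $T \circ \Pi$.
\end{definition}

By \cite[Th.~8.9]{toen}, for any two kernels $\Psi_1, \Psi_2$ on $Z \times Z$ the complex $\RHom(\Psi_1, \Psi_2)$ is the complex of natural transformations between the two functors. In other words, it is the Hochschild cochain complex of $\Perf(Z)$ with coefficients in the dg-bimodule
\begin{equation}\label{eq:bimodule}
  (G, G') \mapsto \RHom(\Psi_1 G, \Psi_2 G').
\end{equation}

\begin{proposition}\label{prop:twist}
There is an isomorphism $\Ext^\bullet(\mT, \mT) \cong \Ext^\bullet(\Pi, \Pi)$.
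\end{proposition}

\begin{proof}
By \eqref{eq:bimodule} it is enough to find a quasi-isomorphism $\RHom(TG, TG') \cong \RHom(G,G')$ of dg-bimodules over $\mK$. All the maps below are morphisms of bimodules.

The functor $R = Pj_*$ is right adjoint to $j^*\colon \mB \to \Perf(Z)$. For $E \in \mB$ put $CE = P(E(-a))[1]$. Applying $P$ to the triangle $E \to j_*j^*E \to E(-a)[1]$, we get a triangle $E \to Rj^*E \to CE$ whose first map is the unit. We claim that for $G \in \mK$ the composition
\begin{equation}\label{eq:adjoints}
  \RHom(G, j^*E) \to \RHom(RG, Rj^*E) \to \RHom(RG, CE)
\end{equation}
is an isomorphism. Indeed, it coincides with the composition
\[
  \RHom(G, j^*E) \to \RHom(j_*G, E(-a)[1]) \to \RHom(Pj_*G, E(-a)[1]).
\]
Here the first map is an isomorphism by Grothendieck duality. The second is an isomorphism by Lemma~\ref{lem:duality} applied to $P^\perp j_* G$. The lemma applies because both $j_*G$ and $Pj_*G \in \mA_X$ are right orthogonal to $\O_X, \ldots, \O_X(m-1)$.

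Now let $E = RG'$, and consider the triangle $j^*E \to G' \to TG' \to j^*E[1]$. The unit is a section of the map $Rj^*E \to RG'$, so the composition $RTG' \to Rj^*E[1] \to CE[1]$ is an isomorphism. We obtain a commutative square
\[
\begin{array}{ccc}
  \RHom(G, TG') & \longrightarrow & \RHom(G, j^*E[1]) \\[2pt]
  \big\downarrow & & \big\downarrow \\[2pt]
  \RHom(RG, RTG') & \longrightarrow & \RHom(RG, CE[1])
\end{array}
\]
in which the bottom map and the right map \eqref{eq:adjoints} are isomorphisms. Hence the top and the left maps have isomorphic fibers. The fiber of the top map is $\RHom(G,G')$. Since $\RHom(RG, RTG') = \RHom(j^*RG, TG')$, the fiber of the left map is $\RHom(TG, TG')$.
\end{proof}

\begin{proposition}\label{prop:rigid}
If $Z$ has no nonzero vector fields, then $\Pi$, and therefore $\mT$, is rigid.
\end{proposition}

\begin{proof}
The sheaf $\O_\Delta$ is rigid, since $H^0(\O_Z) = \Bbbk$ and $H^1(\O_Z) = \Hom(\Omega^1_Z, \O_Z) = 0$. So we may assume that $m > 0$. By semiorthogonality $\RHom(\Pi,\Pi) = \RHom(\O_\Delta, \Pi)$.

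We first use the height estimate of \cite{kuznetsov-height}. Expanding the convolution that defines $\Pi$, we see that $\Pi'$ is an iterated extension of objects $\O_Z(-k) \boxtimes \O_Z(l)[s]$ with $0 \leq l \leq k < m$ and $0 \leq s < m$. Since $Z$ is Gorenstein,
\[
  \RHom(\O_\Delta, \O_Z(-k) \boxtimes \O_Z(l)) = \RGamma(\O_Z(l-k+m))[1-n],
\]
which is concentrated in degree $n-1$. Thus $\Ext^t(\O_\Delta, \Pi') = 0$ for $t < n-m = d+a-2$. This proves the claim if $d + a \geq 5$. In the only other case $(d,a) = (3,1)$ it proves everything except the vanishing of $\Ext^1(\Pi,\Pi)$.

In that case $Z$ is a cubic hypersurface $\{g = 0\}$ in a projective space $\P' = \P(V')$ of dimension $n = m+2$. We use the subscript $\omega$ for the twist of a kernel by $\omega_Z = \O_Z(-m)$ on the second factor. For $G \in \mK$ the functor $\RHom(G,-)$ vanishes on $\O_Z(-m), \ldots, \O_Z(-1)$ by Serre duality. So \eqref{eq:bimodule} and Lemma~\ref{lem:periodicity} for $Z \subset \P'$ give
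\[
  \RHom(\Pi, \Pi'_\omega) = 0, \qquad \RHom(\Pi,\Pi) \cong \RHom(\Pi, \Pi_\omega)[2m/3].
\]
We also have $\RHom(\Pi', \Pi_\omega) = 0$, because $\Pi$ annihilates $\O_Z(k)$ for $0 \leq k < m$ and
\[
  \RHom(\O_Z(-k) \boxtimes \O_Z(l), \Pi_\omega) = \RHom(\O_Z(l), \Pi_\omega(\O_Z(k))).
\]
The two vanishings identify both ends of the composition
\[
  \RHom(\Pi, \Delta_*\omega_Z) \to \RHom(\O_\Delta, \Delta_*\omega_Z) \to \RHom(\O_\Delta, \Pi_\omega)
\]
with $\RHom(\Pi,\Pi_\omega)$, which is thus a direct summand of the middle term. It remains to show that $\Ext^t(\O_\Delta, \Delta_*\omega_Z) = 0$ for $t = 1 + 2m/3$.

By the Hochschild--Kostant--Rosenberg theorem for singular schemes \cite{buchweitz-flenner} we have $\Delta^*\O_\Delta \cong \bigoplus_s \Lambda^s \mathbb{L}_Z[s]$, where $\mathbb{L}_Z = [\O_Z(-3) \to \Omega^1_{\P'}|_Z]$. So there is a spectral sequence converging to $\Ext^\bullet(\O_\Delta, \Delta_*\omega_Z)$ whose first page consists of the groups
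\[
  H^u\bigl(Z, \Lambda^b T_{\P'}(3c-m)|_Z\bigr), \qquad b, c, u \geq 0,
\]
placed in total degree $b+2c+u$. The first differential is the contraction with $dg$, up to nonzero scalars. Note that $\Lambda^b T_{\P'}(3c-m) = \Omega^{n-b}_{\P'}(3c+3)$. By Bott's formula the restriction of this bundle to $Z$ has no higher cohomology and all its sections extend to $\P'$, with the only exception of $c = 0$ and $b+u = n-1$. The exception has total degree $m+1 > t$.

So in degree $t$ we have $u = 0$, the number $b$ is odd and less than $n$, and $3c-m = -3(b-1)/2$. The bundle $\Lambda^b T_{\P'}(-3(b-1)/2)$ has sections only if $3(b-1)/2 \leq b$, that is, for $b = 1$ and $b = 3$. We check that in both cases the first differential is injective.

For $b = 1$ it is the map $H^0(T_{\P'}|_Z) \to H^0(\O_Z(3))$, whose kernel consists of vector fields on $Z$. For $b = 3$ a section is given by an element $\alpha \in \Lambda^3 V'$. Let $\vartheta$ be the Euler vector field on $V'$. If $\alpha$ lies in the kernel, then $\vartheta \wedge \iota_{dg}\alpha = g\beta$ for some $\beta \in \Lambda^3 V'$. This gives $\vartheta \wedge \beta = 0$, so $\beta = 0$. Contracting the equality $\vartheta \wedge \iota_{dg}\alpha = 0$ with $dg$, we get $3g \cdot \iota_{dg}\alpha = 0$. The partial derivatives of $g$ are linearly independent, since a cone has nonzero vector fields. Hence $\alpha = 0$.
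\end{proof}

Definition~\ref{def:twist} works without change for the universal divisor in $X \times Q_\Bbbk$, with the relative projector $\Pi$ and with the base change of $P$. It produces a kernel $\mT_\mB$ on the fiber square of the universal divisor over $Q_\Bbbk$. The cone of $\O_\Delta \to \mT_\mB$ is a perfect complex, so $\mT_\mB$ is relatively perfect, and its formation commutes with base change.

Let $\ell \subset Q_\Bbbk$ be a line, and let $Y \subset X \times \ell$ be the total space of the pencil, with the projection $\rho\colon Y \to \ell$. We write $E_Y$ for the pullback of $E \in \Db(X)$ to $Y$, and $\{e\}$ for the twist by $\rho^*\O_\ell(e)$. The divisor $Y$ has class $\O_X(a) \boxtimes \O_\ell(1)$, so the functor $E \mapsto E_Y$ is fully faithful and
\begin{equation}\label{eq:pushforward}
  \rho_* E_Y = \Cone\bigl(\RGamma(E(-a)) \otimes \O_\ell(-1) \to \RGamma(E) \otimes \O_\ell\bigr).
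\end{equation}

\begin{lemma}\label{lem:recover}
Let $\mB, \mB' \subset \mA_X$ be admissible subcategories. If $\mT_\mB$ and $\mT_{\mB'}$ are isomorphic over a line $\ell \subset Q_\Bbbk$, then $\mB = \mB'$.
\end{lemma}

\begin{proof}
We view both kernels as endofunctors of $\Perf(Y)$. Let $E \in \mA_X$. By \eqref{eq:pushforward} we have $\rho_* E(-k)_Y = 0$ for $0 \leq k < m$, so $\Pi E_Y = E_Y$. The pushforward of $E_Y$ to $X \times \ell$ is the cone of $E(-a) \boxtimes \O_\ell(-1) \to E \boxtimes \O_\ell$. Therefore the octahedral axiom gives a triangle
\[
  (P^\perp E)_Y \to \mT_\mB(E_Y) \to P(E(-a))_Y\{-1\}[2].
\]

Now let $E \in \mB$. Then $\mT_\mB(E_Y) \cong (E_1)_Y\{-1\}$ for some $E_1 \in \mA_X$. Let $G \in \mA_X$ be the projection of $E$ to the right orthogonal of $\mB'$. The same triangle for $\mB'$ takes the form
\[
  G_Y \to (E_1)_Y\{-1\} \to (E_2)_Y\{-1\}
\]
with $E_2 \in \mA_X$. By full faithfulness $G_Y \cong G'_Y\{-1\}$ for some $G' \in \mA_X$.

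We claim that $\RGamma(G(k)) = \RGamma(G'(k)) = 0$ for all $k > -i$. For $k \leq 0$ this is the definition of $\mA_X$. For $k > 0$ we have $-i < k-a < k$, so by induction and \eqref{eq:pushforward} there is an isomorphism $\RGamma(G(k)) \otimes \O_\ell \cong \RGamma(G'(k)) \otimes \O_\ell(-1)$. Both sides must be zero, which proves the claim. Since $\O_X(1)$ is ample, $G = 0$. Thus $\mB \subset \mB'$, and we conclude by symmetry.
\end{proof}

\section{Absence of monodromy}
\label{sec:monodromy}

Let $U^{\mathrm{sm}} \subset U$ be the locus of smooth hypersurfaces. By \cite[Th.~A]{bor} there is an algebraic space $\mathrm{SOD}$, \'etale over $U^{\mathrm{sm}}$, whose points over an affine $U^{\mathrm{sm}}$-scheme $U_1$ are the $U_1$-linear semiorthogonal decompositions of $\Perf(\mX_{U_1})$ with two components. An admissible subcategory $\mB \subset \Db(X)$ of a smooth complex hypersurface defines a closed point $\langle \mB^\perp, \mB \rangle$ of this space, and so it extends over a connected \'etale neighborhood of the equation of $X$. The connected component of $\mathrm{SOD}$ through this point is irreducible, and its function field $K_\mB$ is a finite extension of $K$.

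\begin{definition}
We say that $\mB$ has \emph{no monodromy} if $K_\mB = K$. Equivalently, the generic fiber of the extension of $\mB$ is a base change of an admissible subcategory of $\Db(\mX_K)$.
\end{definition}

\begin{theorem}\label{thm:monodromy}
Let $X$ be a smooth complex Fano hypersurface with $n \geq 3$, $d \geq 3$ and $d \nmid n+2$. An admissible subcategory $\mB \subset \Db(X)$ has no monodromy in each of the following cases:
\begin{enumerate}
\item $\mB$ is contained in $\mA_X$;
\item $2d > n+2$, and $\mB$ is generated by an exceptional object.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $L$ be the Galois closure of $K_\mB$ over $K$. The group $\GL(V)$ acts on $\mathrm{SOD}$, and being connected, it preserves each connected component. So every element of $\GL(V)$ lifts to an automorphism of $K_\mB$. The fields $K_\mB$ and $L$ have the same branch divisor in $U$, hence $L/K$ is symmetric. Let $\mB_L \subset \Db(\mX_L)$ be the generic fiber of the extension of $\mB$. We have to show that $\sigma^*\mB_L = \mB_L$ for every $\sigma \in \mathrm{Gal}(L/K)$, and this can be checked over an algebraic closure $\Bbbk$ of $L$.

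(1) The inclusion into the Kuznetsov component means that certain cohomology groups of a generator vanish, so $\mB_L \subset \mA_{\mX_L}$ by semicontinuity. Let $\Omega \subset Q_L$ be the preimage of $M^+$. It is big by Lemma~\ref{lem:vector fields} and flatness. By Proposition~\ref{prop:rigid} the kernel $\mT_{\mB_L}$ has rigid fibers over $\Omega$. By Proposition~\ref{prop:descent} it is isomorphic to $\sigma^*\mT_{\mB_L} = \mT_{\sigma^*\mB_L}$ over a big open subset of $Q_L$. A big open subset of a projective space over $\Bbbk$ contains a line, so Lemma~\ref{lem:recover} gives $\sigma^*\mB_L = \mB_L$.

(2) Here $m = 0$ and $\omega_X = \O_X(-a)$. Exceptional objects extend over \'etale neighborhoods \cite[Th.~3.5]{hu}, so over $\Bbbk$ the categories $\mB_L$ and $\sigma^*\mB_L$ are generated by exceptional objects $E$ and $E'$. Let $\mT$ be the pullback to $\mZ^2_{Q_L}$ of the kernel of the projector to $\mB_L$. Over $\Bbbk$ this kernel is $E^\vee \boxtimes E$. By Serre duality $\RHom(E, E(-a)) = \Bbbk[-n]$, so for any divisor $Z$ the self-extensions of $E|_Z$ are one-dimensional in degrees $0$ and $n-1 \geq 2$, and vanish otherwise. By the K\"unneth formula the fibers of $\mT$ are rigid. Proposition~\ref{prop:descent} shows that the pullbacks of $E^\vee \boxtimes E$ and $E'^\vee \boxtimes E'$ are isomorphic over some line $\ell \subset Q_\Bbbk$.

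Let $Y$ be the total space of this pencil, and apply the two kernels to $E_Y$. By \eqref{eq:pushforward} we get
\[
  E_Y \oplus E_Y\{-1\}[1-n] \cong E'_Y \otimes \rho^* F
\]
for some $F \in \Db(\ell)$. Restrict to $\{x\} \times \ell \subset Y$, where $x$ is a base point of the pencil in the support of $E$. Such a point exists: otherwise the support of $E$ has dimension at most one, and then $\chi(E,E) = 0$ since $n \geq 3$. We see that $F$ is a direct sum of shifts of line bundles. By the Krull--Schmidt theorem $E_Y \cong E'_Y\{e\}[s]$ for some $e$ and $s$, and restricting to $\{x\} \times \ell$ once more gives $e = 0$. By full faithfulness $E \cong E'[s]$.
\end{proof}

\section{Projectors in the Grothendieck group}
\label{sec:grothendieck}

Let $X$ be a smooth complex hypersurface as above. Let $\Lambda \subset K_0(X)$ be the subring generated by $t = [\O_X(1)]$, so that $\Lambda \cong \Z[t]/(t-1)^{n+1}$. The group $K_0(X \times X)$ is a ring under convolution. Let $I \subset K_0(X \times X)$ be the subgroup generated by the classes of $\O_X(k) \boxtimes \O_X(l)$, and let $\mR = I + \Delta_*\Lambda$. Then $\mR$ is a subring and $I$ is a two-sided ideal in it. For an admissible subcategory $\mB$ the class $e_\mB = [P]$ is an idempotent of $K_0(X \times X)$, and its image on $K_0(X)$ is $K_0(\mB)$.

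\begin{lemma}\label{lem:dichotomy}
The ideal $I$ annihilates the primitive cohomology of $X$, and in particular $1 \notin I$. If $\mB$ has no monodromy, then $e_\mB \in I$ or $1 - e_\mB \in I$.
\end{lemma}

\begin{proof}
The primitive cohomology is nonzero, and it is killed by the product with the hyperplane class. So $I$ acts on it by zero and $\Delta_* t$ acts as the identity. This gives a ring homomorphism $\mR/I \to \Z$. Its kernel is generated by $\Delta_*(t-1)$, hence is nilpotent, and so the only idempotents of $\mR/I$ are $0$ and $1$. It remains to show that $e_\mB \in \mR$.

We use the stratification familiar from the Franchetta problem \cite{fu-laterveer-vial}. The map $\mX \times_U \mX \to \P \times \P$ is a vector bundle over the complement of the diagonal. The preimage of the diagonal is $\mX$, which is a vector bundle over $\P$. By localization and homotopy invariance the Grothendieck group of coherent sheaves on $\mX \times_U \mX$ is generated by the classes of $\O(k) \boxtimes \O(l)$ and $\Delta_*\O(k)$. Hence the same holds for its quotient $K_0(\mX_K \times \mX_K)$.

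Let $U_1$ be a connected \'etale neighborhood of the equation of $X$ over which $\mB$ extends, and let $P_1$ be the kernel of the relative projector. Since $\mB$ has no monodromy, there is an integral combination $c$ of the above classes such that $[P_1] - c$ vanishes over the generic point of $U_1$, and thus over a dense open subset. Choose a smooth curve in $U_1$ through the marked point which meets this open subset, and pass to its local ring at the marked point. There $[P_1] - c$ is a pushforward from the special fiber $X \times X$. The normal bundle of the special fiber is trivial, so the restriction of $[P_1] - c$ to it is zero. Thus $e_\mB \in \mR$.
\end{proof}

\begin{lemma}\label{lem:rank}
Let $\mB_1, \ldots, \mB_s$ be a semiorthogonal sequence of admissible subcategories with $e_{\mB_k} \in I$ for all $k$, and let $q$ be a prime power dividing $d$. Then the groups $K_0(\mB_k)$ are free, and the sum of their ranks is at most $n+2-q$. If $K_0(\mB_k) = 0$, then $e_{\mB_k} = 0$.
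\end{lemma}

\begin{proof}
Let $\mB = \langle \mB_1, \ldots, \mB_s \rangle$. Its projector $P^\perp$ is the composition of those of the $\mB_k$, so $1 - e_\mB$ is the product of the classes $1 - e_{\mB_k}$, and $e_\mB \in I$. Thus $e_\mB$ acts on $K_0(X)$ by a formula
\[
  v \mapsto \sum_\nu \chi(u_\nu, v)\, w_\nu, \qquad u_\nu, w_\nu \in \Lambda.
\]
It follows that $\bigoplus_k K_0(\mB_k) = K_0(\mB) = e_\mB\Lambda$ is a direct summand of $\Lambda$. Let $\mathbb{F}$ be the prime field whose characteristic divides $q$. The rank of $e_\mB \Lambda$ equals the rank of $e_\mB$ on $\Lambda \otimes \mathbb{F}$, and by the formula this is at most the rank of the Euler form on $\Lambda \otimes \mathbb{F}$. We have
\[
  \chi_X(t^k, t^l) = \chi_\P\bigl(t^k, (1 - t^{-d})\, t^l\bigr).
\]
Over $\mathbb{F}$ the element $1 - t^{-d}$ is divisible by $(t-1)^q$. So multiplication by it on $K_0(\P) \otimes \mathbb{F} = \mathbb{F}[t]/(t-1)^{n+2}$ has rank at most $n+2-q$, which gives the bound.

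The Euler form on $\Lambda \otimes \mathbb{Q}$ is nondegenerate, so the composition $\Lambda \otimes \Lambda \twoheadrightarrow I \to \mathrm{End}(\Lambda)$ is injective. Hence $I$ acts faithfully on $\Lambda$, and the last claim follows.
\end{proof}

We can now prove the theorems stated in the introduction.

\begin{theorem}[{= Theorem~\ref{thm:main intro}}]\label{thm:main}
Let $X$ be a smooth complex Fano hypersurface of dimension $n \geq 3$ and degree $d \geq 3$, and let $q$ be the largest prime power dividing $d$. If $\mA_X = \langle \mB_1, \mB_2 \rangle$, then for some $k \in \{1,2\}$ the group $K_0(\mB_k)$ is free of rank at most $d-q$. If $d = q$, then $\mB_k$ is zero or a universal phantom, and $\mA_X$ contains no exceptional objects.
\end{theorem}

\begin{proof}
If $d$ divides $n+2$, one of the components is zero by Theorem~\ref{thm:cy}. Otherwise both components have no monodromy by Theorem~\ref{thm:monodromy}, and by Lemma~\ref{lem:dichotomy} their classes are congruent to $0$ or $1$ modulo $I$. Semiorthogonality gives $e_{\mB_2} e_{\mB_1} = 0$. So in either case $e_{\mB_k} \in I$ for some $k$.

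Apply Lemma~\ref{lem:rank} to the sequence $\mB_k, \langle \O_X \rangle, \ldots, \langle \O_X(i-1) \rangle$. It shows that $K_0(\mB_k)$ is free of rank at most $n+2-q-i = d-q$. If $d = q$, the lemma also gives $e_{\mB_k} = 0$. For a smooth projective variety $Y$, the Grothendieck group and the Hochschild homology of $\mB_k \boxtimes \Db(Y)$ are the images of the projector acting on those of $X \times Y$. This action depends only on the class $e_{\mB_k}$, so both are zero.

Finally, an exceptional object $E \in \mA_X$ would give a decomposition $\mA_X = \langle E^\perp, E \rangle$. The Hochschild homology of $\mA_X$ contains the primitive cohomology of $X$, which has dimension greater than one. So both components would have nonzero Hochschild homology, and this is impossible for $d = q$.
\end{proof}

\begin{theorem}[{= Theorem~\ref{thm:length intro}}]\label{thm:length}
In the setting of Theorem~\textup{\ref{thm:main}} assume that $2d > n+2$. Then every exceptional collection in $\Db(X)$ has length at most $n+2-q$. If $d = q$, the maximal length is $n+2-d$.
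\end{theorem}

\begin{proof}
Since $d < n+2 < 2d$, the degree does not divide $n+2$. Let $E$ be an exceptional object. By Theorem~\ref{thm:monodromy} and Lemma~\ref{lem:dichotomy} the class $e = [E^\vee \boxtimes E]$ is congruent to $0$ or $1$ modulo $I$. It acts on cohomology with rank one, so it cannot be the identity on the primitive cohomology. Hence $e \in I$, and the bound follows from Lemma~\ref{lem:rank}. For $d = q$ it is attained by $\O_X, \ldots, \O_X(i-1)$.
\end{proof}

\end{document}
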